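\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Int}{\operatorname{int}}

\begin{document}

\begin{center}
{\bf\Large Deformation of maps to branched coverings in all dimensions}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}\noindent
We show that a map between closed oriented smooth $n$-manifolds, $n\geq 4$, is homotopic to a branched covering whenever it is surjective on fundamental groups and its degree exceeds a constant depending only on $n$. This extends a theorem of Edmonds from dimension three to all higher dimensions. The proof realizes the bordism class of the map by a branched covering, and then removes the superfluous handles by concordance moves on a quandle coloring of the branch set. As applications, we determine the manifolds which are branched covered by a sphere, and we classify the quasiregularly elliptic manifolds among simply connected $5$-manifolds and among $(k-1)$-connected $2k$-manifolds.
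\end{abstract}

\begin{center}
branched covering, quandle coloring, bordism, mapping degree, quasiregular ellipticity
\end{center}

\section{Introduction.}

A branched covering $M\to N$ between closed oriented $n$-manifolds has positive degree. It is natural to ask, conversely, which maps of positive degree can be deformed to branched coverings. Edmonds answered this for surfaces \cite{Ed1}. He also proved that a map of $3$-manifolds of degree at least $3$ which is onto on $\pi_1$ is homotopic to a branched covering \cite{Ed2}. In higher dimensions, every $M$ is a branched covering of $S^n$ \cite{Al}, because a simplex mapped with the wrong orientation can be sent onto the complement of its image instead. No such device exists for a general target, and to our knowledge no analogue of Edmonds' theorem for general targets has been available in any dimension $n\geq 4$.

Our approach has a parallel in Nosaka's study of quandle invariants of links. In \cite[\S 4]{Nos} a colored link is sent to a branched covering space together with a map to a classifying space. The two concordance relations for colorings, namely the birth of a trivial circle and a saddle between arcs of the same color, then become bordisms. Conversely, bordism classes are realized by colorings \cite[\S 6.3]{Nos}. Our proof resembles this scheme, with the target $N$ in place of the classifying space, and we keep track of the individual handles. The outcome is as follows.

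\begin{thm}[Theorem \ref{main}]\label{intro}
For every $n\geq 4$ there is a constant $c(n)$ with the following property. Let $f:M\to N$ be a map between closed connected oriented smooth $n$-manifolds. If $f_*:\pi_1(M)\to\pi_1(N)$ is surjective and $\deg f\geq c(n)$, then $f$ is homotopic to a PL branched covering.
\end{thm}

\noindent
Some bound growing with $n$ is needed, since a branched covering $T^n\to S^n$ has degree at least $n$ \cite{BE1}.

Let us compare this with previous work. The closest results are four-dimensional. Piergallini and Zuddas \cite{PZ} characterized the $4$-manifolds which are branched coverings of connected sums of copies of $\pm\mathbb{CP}^2$, of $S^2\times S^2$, or of $S^3\times S^1$; see also the recent preprint \cite{Z} on simply connected $4$-manifolds. The reader should be warned of a conflict in the literature. The paper \cite{PS} asserts, as a case of a more general statement on tori, that there is no branched covering $T^4\to\#^3(S^2\times S^2)$, although there are maps of arbitrarily large degree. This would contradict Theorem \ref{intro}. However, such coverings were later constructed in \cite{PZ}, and the classification in \cite{HP} relies on that construction. Our theorem agrees with \cite{PZ}, and its proof uses neither \cite{PS} nor \cite{PZ}.

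We emphasize two applications. First, $N$ is branched covered by $S^n$ if and only if its universal cover is a closed rational homology sphere (Corollary \ref{sphere}).

The second concerns Gromov's problem \cite{Gr} of deciding which simply connected closed manifolds are quasiregularly elliptic. Strong obstructions were found by Prywes \cite{Pr} and by Heikkil\"a and Pankka \cite{HP}. Together with the constructions of \cite{Ri,PZ}, they settle dimension four. Theorem \ref{intro} supplies constructions in every dimension (Corollary \ref{torus}). For instance, a simply connected closed $5$-manifold is quasiregularly elliptic exactly when $b_2\leq 4$, and $\#^r(S^k\times S^k)$ is so exactly when $2r\leq\binom{2k}{k}$ (Corollary \ref{classif}).

This paper is organized as follows. Section \ref{review} reviews branched coverings and colorings, and Section \ref{results} states our results. Section \ref{moves} studies the concordance moves. Section \ref{prelim} prepares a map in general position. Section \ref{proof} proves the main theorem, and Section \ref{examples} derives the applications. Appendix \ref{app} contains the proof of the general position statement.

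\vskip 0.7pc
\noindent
{\bf Conventional notation.} Throughout, $n\geq 4$, and $M$ and $N$ are closed connected oriented smooth $n$-manifolds. The term PL refers to smooth triangulations. Any two of these differ by a PL homeomorphism homotopic to the identity \cite{Mu}. Standard PL topology, as in \cite{RS}, is used freely. Paths are composed from left to right, and permutations act on the right.

\section{Review of branched coverings and colorings}\label{review}

\subsection{Review of branched coverings}

Let $W$ be a closed oriented PL $n$-manifold. A PL map $g:W\to N$ is a {\it branched covering} if, for triangulations making $g$ simplicial, every $n$-simplex is mapped onto an $n$-simplex preserving orientation. Two $n$-simplices with a common $(n-1)$-face then go to opposite sides of its image. Hence $g$ is a local homeomorphism off the $(n-2)$-skeleton.

We call a point of $W$ {\it regular} if $g$ is a local homeomorphism there. The image of the non-regular points is the {\it branch set} $B$. It is a subpolyhedron of dimension at most $n-2$, and $g$ is an ordinary covering over $N\setminus B$.

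A continuous map $F$ of class $W^{1,n}_{\rm loc}$ between oriented Riemannian $n$-manifolds is {\it quasiregular} if $\|DF\|^n\leq K\det DF$ almost everywhere, for some constant $K$. The manifold $N$ is {\it quasiregularly elliptic} if there is a non-constant quasiregular map $\R^n\to N$. A PL branched covering $M\to N$ is quasiregular, since it is an orientation-preserving smooth embedding on each of finitely many closed simplices.

\subsection{Review; colorings by twisted transpositions}\label{colors}

Let $\pi$ be a group and $d\geq 3$. For $\lambda\in\pi$ and distinct $a,b\in\{1,\dots,d\}$, let $(a,\lambda,b)$ denote the following element of the wreath product $\pi\wr\mathfrak S_d$. Its permutation is $(a\,b)$, its labels at $a$ and $b$ are $\lambda$ and $\lambda^{-1}$, and its other labels are trivial. Thus $(a,\lambda,b)=(b,\lambda^{-1},a)$. These elements form a quandle under conjugation. Quandles of this shape, with $d=4$, were used for coverings of $S^3$ in \cite{HN}. In \S\ref{cords} they will color a part of the branch set, and $\pi$ will be the fundamental group of the covering space.

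\section{Results on the deformation of maps}\label{results}

\subsection{The main theorem}

We fix a number $\delta=\delta(n)$ such that every closed smooth $n$-manifold has arbitrarily fine smooth triangulations with at most $\delta$ $n$-simplices at each vertex. Such a number exists by Whitney's construction \cite[Chapter IV, Part B]{Wh}. Indeed, for a manifold embedded in $\R^{2n+1}$, his triangulations are isomorphic to subcomplexes of the second barycentric subdivision of a cubical lattice. Put
$$c(n):=n^2\delta+n(2^n-1)+3^n .$$
If $f:M\to N$ has positive degree, then $f_*\pi_1(M)$ has finite index in $\pi_1(N)$. We call the quotient of $\deg f$ by this index the {\it primitive degree} of $f$.

\begin{thm}\label{main}
Every map $f:M\to N$ of primitive degree at least $c(n)$ is homotopic to a PL branched covering.
\end{thm}

\begin{rem}
We do not determine the best constant. By \cite{BE1} it is at least $n$.
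\end{rem}

\subsection{Application; coverings by spheres and tori}

\begin{cor}\label{sphere}
The following are equivalent.
\begin{enumerate}
\item[(a)] There is a PL branched covering $S^n\to N$.
\item[(b)] There is a non-constant quasiregular map $S^n\to N$.
\item[(c)] The universal cover of $N$ is closed and has the rational homology of $S^n$.
\end{enumerate}
\end{cor}

\begin{cor}\label{torus}
Let $N$ be simply connected. Then there is a PL branched covering $T^n\to N$ if and only if there is a map $T^n\to N$ of non-zero degree. In this case $N$ is quasiregularly elliptic. If $N$ is formal, these conditions hold if and only if $H^*(N;\Q)$ embeds in $\bigwedge^*\Q^n$ as a graded algebra.
\end{cor}

\begin{cor}\label{classif}
\begin{enumerate}
\item[(I)] A simply connected closed $5$-manifold is quasiregularly elliptic if and only if $b_2\leq 4$.
\item[(II)] Let $k\geq 2$. A $(k-1)$-connected closed $2k$-manifold is quasiregularly elliptic if and only if
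$$b_k\leq\binom{2k}{k}\quad(k\text{ odd}),\qquad\qquad \max(b_k^+,b_k^-)\leq\frac12\binom{2k}{k}\quad(k\text{ even}).$$
\end{enumerate}
\end{cor}

\noindent
The case $k=2$ of (II) is due to \cite{HP,PZ}. The necessity in (I) and (II) is a consequence of \cite{HP}; what is new is the sufficiency.

\begin{rem}
The obstruction in \cite{HP} is the existence of an embedding over $\R$. We do not treat manifolds whose cohomology embeds over $\R$ but not over $\Q$. Nor do we decide whether quasiregular ellipticity agrees in general with its Lipschitz counterpart; see \cite{MP}.
\end{rem}

\section{Concordance moves and handles}\label{moves}

\subsection{Births and saddles}

We first give $n$-dimensional moves resembling the two concordance relations of \cite{Nos}. The local model is the description of a handle as a double branched covering of a ball, which goes back to Montesinos \cite{Mo}.

Let $j\in\{0,1\}$, and regard discs as cubes. Let $\iota$ be the involution of the handle $D^{j+1}\times D^{n-j}$ which changes the sign of the first coordinate in each factor. It preserves the orientation, and the quotient is an $(n+1)$-ball. Put
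$$\partial_-=S^j\times D^{n-j},\qquad \partial_+=D^{j+1}\times S^{n-j-1}.$$
For $j=0$, the map $\partial_-\to\partial_-/\iota$ is the trivial double covering of an $n$-ball. For $j=1$, it is the double covering of an $n$-ball branched along two parallel $(n-2)$-discs. In both cases the complementary part $\partial_+/\iota$ of the boundary sphere is an $n$-ball as well. The map $\partial_+\to\partial_+/\iota$ is a double covering branched along $D^j\times S^{n-j-2}$.

\begin{lem}\label{handle}
Let $g:W\to N$ be a branched covering and $D\subset N$ a PL $n$-ball. Let $T$ be a union of components of $g^{-1}(D)$ such that $T\to D$ is isomorphic to $\partial_-\to\partial_-/\iota$. Let $W'$ be obtained from $W$ by replacing $T$ with $\partial_+$, that is, by surgery on $S^j\subset T$. Then there is a branched covering $g':W'\to N$ which agrees with $g$ outside $T$, and $g\sqcup g'$ extends over the trace of the surgery.
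\end{lem}

\begin{proof}
The balls $\partial_+/\iota$ and $\partial_-/\iota\cong D$ have the same boundary. Extend the identity of this boundary to a PL homeomorphism $\partial_+/\iota\to D$, and compose it with the quotient map. This defines $g'$. Since $\iota$ preserves orientation, the trace is oriented, and $g'$ preserves orientation on every simplex. The map extends over the handle because $D$ is contractible.
\end{proof}

We call the move with $j=0$ a {\it birth}, and the move with $j=1$ a {\it saddle}. A birth adds a trivial $(n-2)$-sphere to the branch set, and attaches a $1$-handle to the covering space. A saddle attaches a $2$-handle. Neither changes the degree.

\subsection{The circles on which saddles can operate}\label{cords}

The circle of a saddle is mapped into a ball, so it is null-homotopic in $N$. We show that, after some births, there is no other restriction. The use of a third sheet for this purpose is familiar from low dimensions \cite{BE2,Mo}.

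Let $g:W\to N$ be a branched covering of degree $d\geq 3$, with $W$ connected. Choose a ball $D_0\subset N$ over which $g$ is a trivial covering, and number its sheets $1,\dots,d$. In disjoint balls inside $D_0$, perform $d-1$ births, joining the sheet $1$ to the sheets $2,\dots,d$ in turn. Denote the result by $g_1:W_1\to N$, and the new branch spheres by $S_2,\dots,S_d$.

\begin{prop}\label{saddles}
Assume that every fibre of $g$ contains a regular point. Then, for any elements $k_1,\dots,k_r$ of the kernel of $\pi_1(W_1)\to\pi_1(N)$, there are saddles of $g_1$, in pairwise disjoint balls, whose circles are freely homotopic to $k_1,\dots,k_r$.
\end{prop}

\begin{proof}
Since $d\geq 3$, every fibre of $g_1$ also contains a regular point. Let $B$ be the branch set of $g_1$, and put $U=N\setminus B$. Fix $y_0\in D_0$ outside the balls of the births, with preimages $x_1,\dots,x_d$.

The set $g_1^{-1}(D_0)$ is a connected sum of $d$ balls along a tree, so it is simply connected. We use it as the base point of $\pi:=\pi_1(W_1)$. Thus every path between two of the points $x_a$ defines an element of $\pi$.

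For $u\in\pi_1(U,y_0)$, the lift of $u$ from $x_a$ ends at a point $x_{a\cdot u}$ and defines a label $h_a(u)\in\pi$. We have
$$h_a(uv)=h_a(u)\,h_{a\cdot u}(v).$$
We note two facts.
\begin{enumerate}
\item[(P1)] Every permutation is induced by a loop whose labels are all trivial. Indeed, the meridians of the spheres $S_i$ inside $D_0$ induce the transpositions $(1\,i)$.
\item[(P2)] Every element of $\pi$ is of the form $h_1(u)$. Indeed, $g_1^{-1}(B)$ has codimension at least two, so every loop at $x_1$ can be pushed off it.
\end{enumerate}

By a {\it cord} we mean a path from $y_0$ to one of the spheres $S_i$ which lies in $U$ except for its end point. Exactly two lifts of a cord $c$ have the same end point. Suppose that they start at $x_a$ and $x_b$, and let $\lambda\in\pi$ be the class of the first followed by the inverse of the second. We say that $c$ has {\it color} $(a,\lambda,b)$.

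Let $m_c$ be the loop which runs along $c$, once around $S_i$, and back. Its permutation and labels are those of the element $(a,\lambda,b)$ of \S\ref{colors}. Directly from the definition, we have the coloring rule
\begin{equation}\label{rule}
c\text{ has color }(a\cdot u,\ \lambda,\ b\cdot u)\ \Longrightarrow\ uc\text{ has color }\bigl(a,\ h_a(u)\,\lambda\,h_b(u)^{-1},\ b\bigr).
\end{equation}

Let $H\subset\pi$ be the set of all $\lambda$ such that $(a,\lambda,b)$ is the color of some cord. By (P1) and \eqref{rule}, this set does not depend on the ordered pair $(a,b)$. Hence $H=H^{-1}$. A cord inside $D_0$ shows that $1\in H$. If $c$ and $c'$ have colors $(1,\lambda,3)$ and $(3,\mu,2)$, then $m_cc'$ has color $(1,\lambda\mu,2)$. Therefore $H$ is a subgroup.

By \eqref{rule} again, $h_a(u)Hh_b(u)^{-1}\subset H$ for all $u$ and all $a\neq b$. It follows that $h_a(u)h_b(u)^{-1}\in H$, and then that $h_a(u)Hh_a(u)^{-1}\subset H$. By (P2), $H$ is normal. Consequently
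$$\phi:\pi_1(U,y_0)\longrightarrow\pi/H,\qquad \phi(u)=h_a(u)H$$
is independent of $a$, and is a homomorphism.

Let $u$ be a loop which runs along a path, around a small meridian of an $(n-2)$-simplex of $B$, and back. The fibre over the center of that meridian contains a regular point. The lift of $u$ which passes near this point is closed and null-homotopic, so $\phi(u)=1$. Such loops generate the kernel of $\pi_1(U)\to\pi_1(N)$. Hence $\phi$ factors through $\pi_1(N)$.

Now write $k_s=h_1(u)$ by (P2). The image of $u$ in $\pi_1(N)$ is that of $k_s$, which is trivial. Thus $\phi(u)=1$, that is, $k_s\in H$.

Choose cords $c_s$ and $c_0$ of colors $(1,k_s,2)$ and $(1,1,2)$. The path $\alpha_s=c_0^{-1}c_s$ has two lifts with common end points, and these form a loop freely homotopic to $k_s$. By general position we may deform the $\alpha_s$ to disjoint embedded arcs, keeping their ends on the spheres $S_i$ and their interiors in $U$.

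A regular neighborhood $D$ of $\alpha_s$ consists of two small balls, each meeting $B$ in a standard $(n-2)$-disc, joined by a thin tube. The component of $g_1^{-1}(D)$ containing the loop is the double covering of $D$ branched along these two discs. Hence Lemma \ref{handle} applies with $j=1$.
\end{proof}

\section{Preliminaries; folded maps in general position}\label{prelim}

We will start from a map which may fold, but only in a controlled way.

\begin{prop}\label{initial}
For every $f:M\to N$ there are a smooth triangulation $K$ of $M$ and a PL map $g_0$ homotopic to $f$ such that:
\begin{enumerate}
\item[(i)] $g_0$ embeds every $n$-simplex of $K$;
\item[(ii)] for every $y\in N$, at most $n^2\delta$ of the $n$-simplices $\sigma$ satisfy $y\in g_0(\partial\sigma)$.
\end{enumerate}
\end{prop}

\noindent
The proof is a routine use of general position, and is given in Appendix \ref{app}.

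We call an $n$-simplex of $K$ {\it positive} or {\it negative} according as $g_0$ preserves or reverses its orientation. For $y\in N$, let $p(y)$ be the number of positive simplices $\sigma$ with $y\in g_0(\Int\sigma)$. Let $q(y)$ be the number of negative simplices $\sigma$ with $y\in g_0(\sigma)$.

\begin{lem}\label{count}
If $\deg f=d$, then $p(y)-q(y)\geq d-n^2\delta$ for every $y\in N$.
\end{lem}

\begin{proof}
Let $a^+$ and $a^-$ be the numbers of positive and negative simplices $\sigma$ with $y\in g_0(\partial\sigma)$. A generic point near $y$ is covered by at most $p(y)+a^+$ positive simplices, and by at least $q(y)-a^-$ negative ones. Hence $d\leq p(y)-q(y)+a^++a^-$. Now apply (ii).
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof}

\subsection{Outline of the proof}

Let $\bar N\to N$ be the finite covering corresponding to $f_*\pi_1(M)$. The lift $M\to\bar N$ is onto on $\pi_1$, and its degree is the primitive degree of $f$. So we may assume that $f_*$ is onto and that $d=\deg f\geq c(n)$.

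The proof has two steps. First we cut the negative simplices into small bricks, and cancel each brick against a positive sheet lying over the same place. This is modelled on Hopf's cancellation of preimages of opposite sign. Each cancellation adds a $1$-handle to the source, and we obtain the following.

\begin{prop}\label{realize}
There is an oriented PL cobordism from $M$ to a manifold $W$, consisting of $1$-handles only, together with a map from it to $N$, such that:
\begin{enumerate}
\item[(i)] the restriction to $M$ is homotopic to $f$;
\item[(ii)] the restriction $g$ to $W$ is a branched covering, and every fibre of $g$ contains a regular point.
\end{enumerate}
\end{prop}

\noindent
Second, we cancel all the $1$-handles by saddles, using Proposition \ref{saddles}.

\subsection{Realization of the bordism class}

Take $K$ and $g_0$ as in Proposition \ref{initial}. Let $\beta_1,\dots,\beta_m$ be the negative simplices.

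\begin{lem}\label{bricks}
Each $\beta_j$ can be divided into finitely many convex $n$-cells, called bricks, and each brick $e$ can be assigned a PL ball $\tilde e\subset M$, called its partner, so that the following hold.
\begin{enumerate}
\item[(i)] The partner $\tilde e$ lies in the interior of a positive simplex, and $g_0(\tilde e)=g_0(e)$.
\item[(ii)] The partners are pairwise disjoint.
\item[(iii)] Over every point of $N$ there is an interior point of a positive simplex which lies in no partner.
\end{enumerate}
\end{lem}

\begin{proof}
Identify $\beta_j$ affinely with a simplex in $\R^n$. We will choose a cubical grid in $\R^n$, and the bricks will be those intersections of $\beta_j$ with closed cubes which have non-empty interior. Let $L_j\subset\beta_j$ be the part lying on the hyperplanes of the grid. A point of $\beta_j$ lies in at most $2^n$ bricks, and in only one if it is not in $L_j$. Each brick meets at most $3^n-1$ other bricks of $\beta_j$.

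We treat $\beta_1,\beta_2,\dots$ in turn, and maintain the condition
\begin{equation}\label{walls}
\dim\bigl(g_0(L_{j_1})\cap\dots\cap g_0(L_{j_s})\bigr)\leq n-s\qquad\text{for all }j_1<\dots<j_s .
\end{equation}
In particular, no point lies in more than $n$ of the sets $g_0(L_i)$.

Suppose that $\beta_1,\dots,\beta_{j-1}$ have been treated, where $1\leq j\leq m+1$. Let $O_j$ be the union of the interiors of the positive simplices, minus the partners chosen so far. This set is open, and $g_0$ is a local homeomorphism on it. By \eqref{walls}, a point $y\in N$ lies in the images of at most $q(y)+n(2^n-1)$ of the bricks constructed so far. The partner of each of them removes one point over $y$.Lemma \ref{count} therefore gives
\begin{equation}\label{avail}
\#\bigl(O_j\cap g_0^{-1}(y)\bigr)\ \geq\ p(y)-q(y)-n(2^n-1)\ \geq\ d-n^2\delta-n(2^n-1)\ \geq\ 3^n .
\end{equation}
For $j=m+1$ this proves (iii).

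Let $j\leq m$. By \eqref{avail}, every $y\in N$ has an open neighborhood $V_y$ over which $O_j$ contains $3^n$ disjoint sheets, each mapped homeomorphically onto $V_y$. Choose the mesh of the grid so small that, wherever the grid is placed, the image of any brick together with all bricks meeting it lies in some $V_y$.

Next, translate the grid generically. Then its hyperplanes cut each of the finitely many polyhedra
$$\beta_j\cap g_0^{-1}\bigl(g_0(L_{j_1})\cap\dots\cap g_0(L_{j_s})\bigr),\qquad j_1<\dots<j_s<j,$$
in a set of smaller dimension. Since $g_0$ embeds $\beta_j$, condition \eqref{walls} persists.

It remains to choose the partners of the bricks of $\beta_j$ inside $O_j$. We do so one at a time. Given a brick $e$, take $V_y$ as above, and let $e'$ be a brick of $\beta_j$ whose partner has already been chosen. If $e'$ misses $e$, then their images are disjoint, and $\tilde e'$ causes no trouble. If $e'$ meets $e$, then $\tilde e'$ is a lift of the connected set $g_0(e')\subset V_y$. By uniqueness of lifts it meets at most one of the $3^n$ sheets.

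Thus at most $3^n-1$ sheets are excluded. We let $\tilde e$ be the lift of $g_0(e)$ to one of the remaining sheets.
\end{proof}

\begin{proof}[Proof of Proposition \ref{realize}]
We describe one cancellation. Let $g':W'\to N$ be a PL map from a closed oriented PL manifold. Let $e$ and $\tilde e$ be disjoint PL $n$-balls in $W'$ which $g'$ embeds, with opposite orientations, onto the same ball $b$. Remove the interiors of $e$ and $\tilde e$, and identify the points of $\partial e$ and $\partial\tilde e$ having the same image. This gives a closed oriented PL manifold $W''$ and a PL map $g'':W''\to N$.

Up to a collar, $W''$ is the result of attaching the $1$-handle $b\times[0,1]$ along $e\sqcup\tilde e$. The projection of the handle to $b$ extends $g'\sqcup g''$ over the trace.

Starting from $g_0$, we cancel the bricks of Lemma \ref{bricks} against their partners, in any order. We check that this is possible at each stage. A brick which has not yet been cancelled survives as an embedded ball, because only interiors of other bricks and of partners have been removed, and the induced map to $N$ is injective on it. Its partner is disjoint in $M$ from all bricks and from all other partners. So no earlier identification has touched the partner, and it is still disjoint from the brick.

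In the end we obtain a PL map $g:W\to N$. The manifold $W$ is the union of the positive simplices with the interiors of the partners removed. On each of these pieces $g$ is an orientation-preserving embedding. Hence $g$ is a branched covering. The points in Lemma \ref{bricks}(iii) have neighborhoods which were never altered, so they are regular.
\end{proof}

\subsection{Cancellation of the handles}

\begin{proof}[Proof of Theorem \ref{main}]
Take $g:W\to N$ as in Proposition \ref{realize}. It is bordant to $f$, so it has degree $d$, and $W$ is connected. Perform the births of \S\ref{cords} to obtain $g_1:W_1\to N$.

By Lemma \ref{handle}, we now have an oriented cobordism $\mathcal V$ from $M$ to $W_1$ consisting of $1$-handles, say $r$ of them, and a map $G:\mathcal V\to N$ extending $g_0\sqcup g_1$. After an isotopy, we may regard the handles as attached disjointly to $M\times[0,1]$. Then
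$$\pi_1(W_1)\cong\pi_1(\mathcal V)\cong\pi_1(M)*\langle t_1,\dots,t_r\rangle ,$$
where $t_s$ runs once over the $s$-th handle.

Since $f_*$ is onto, there are $w_s\in\pi_1(M)$ with $G_*(t_sw_s)=1$. Apply Proposition \ref{saddles} to $k_s=t_sw_s$, and perform the resulting saddles. This attaches $r$ $2$-handles to $\mathcal V$, along disjoint circles $\gamma_s$ freely homotopic to $t_sw_s$. We obtain a cobordism $\mathcal V'$ from $M$ to a manifold $M'$, and a map $G':\mathcal V'\to N$. This map restricts to $g_0$ on $M$ and to a branched covering on $M'$.

The classes $t_sw_s$ are also represented by disjoint circles $\gamma'_s\subset W_1$ such that $\gamma'_s$ crosses the belt sphere of the $s$-th $1$-handle transversally once, and misses the other belt spheres. Since $n\geq 4$, homotopic families of disjoint circles in $W_1$ are ambient isotopic. So we may assume that $\gamma_s=\gamma'_s$.

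The $1$-handles and $2$-handles therefore cancel in pairs, whatever the framings are. Hence $\mathcal V'$ is PL homeomorphic to $M\times[0,1]$ relative to $M$. Under this homeomorphism, $G'$ is a homotopy from $g_0\simeq f$ to a PL branched covering $M\to N$.
\end{proof}

\section{Examples; quasiregularly elliptic manifolds}\label{examples}

\subsection{On coverings by spheres}

\begin{proof}[Proof of Corollary \ref{sphere}]
Clearly (a) implies (b). A non-constant quasiregular map $S^n\to N$ has positive degree. Its lift to the universal cover $\widetilde N$ then forces $\widetilde N$ to be closed, and is injective on rational cohomology. Thus (b) implies (c).

Assume (c). By the rational Hurewicz theorem there is a map $S^n\to\widetilde N$ of non-zero degree. A suitable multiple of it has degree at least $c(n)$, and so is homotopic to a branched covering by Theorem \ref{main}. Compose this with $\widetilde N\to N$.
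\end{proof}

\subsection{On coverings by tori}

For an integer $m$, let $[m]:T^n\to T^n$ denote multiplication by $m$.

\begin{proof}[Proof of Corollary \ref{torus}]
Let $f:T^n\to N$ have non-zero degree. After a reflection of $T^n$, we may assume that the degree is positive. Then $f\circ[m]$ has degree at least $c(n)$ for large $m$, and Theorem \ref{main} gives a branched covering. Its composite with $\R^n\to T^n$ is quasiregular. Conversely, a branched covering has non-zero degree, and a map of non-zero degree embeds $H^*(N;\Q)$ in $H^*(T^n;\Q)=\bigwedge^*\Q^n$.

Now let $N$ be formal, and let an embedding of algebras be given. By \cite{Su} it is induced by a map $\varphi$ from $T^n$ to the rationalization $N_\Q$. The homotopy groups of the fibre of $N\to N_\Q$ are torsion. Hence each obstruction to lifting $\varphi$ to $N$ is a class of finite order and positive degree in the cohomology of $T^n$. Such a class is killed by some $[m]^*$. After finitely many steps we find that some $\varphi\circ[m]$ lifts to $N$. The lift is non-zero on $H^n(N;\Q)$, so it has non-zero degree.
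\end{proof}

\subsection{On $5$-manifolds and highly connected manifolds}

We use two known theorems. First, if a closed oriented $n$-manifold $N$ is quasiregularly elliptic, then $H^*(N;\R)$ embeds in $\bigwedge^*\R^n$ as a graded algebra \cite{HP}. Second, a $(k-1)$-connected closed manifold of dimension at most $4k-2$, with $k\geq 2$, is formal \cite{Mi}. So all the manifolds in Corollary \ref{classif} are formal.

\begin{proof}[Proof of Corollary \ref{classif}]
(I) Here $H^1=H^4=0$. An embedding of $H^*(N;\R)$ sends $H^2$ onto a subspace $V\subset\bigwedge^2\R^5$ with $V\wedge V=0$. The non-zero elements of $V$ are then decomposable, and the corresponding planes meet pairwise. Such planes either contain a common line or lie in a common $3$-space. Hence $b_2=\dim V\leq 4$.

Conversely, let $b_2\leq 4$. Send a basis of $H^2(N;\Q)$ to the forms $e_1\wedge e_i$ with $2\leq i\leq b_2+1$. Send the Poincar\'e dual basis of $H^3(N;\Q)$ to the dual $3$-forms, and the orientation class to $e_1\wedge\dots\wedge e_5$. This embeds $H^*(N;\Q)$ in $\bigwedge^*\Q^5$, and Corollary \ref{torus} applies.

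(II) The cohomology algebra is determined by the intersection form on $H^k$. An embedding of algebras amounts to an isometric embedding of a non-zero multiple of this form in $\bigwedge^k$. The form on $\bigwedge^k\Q^{2k}$ has rank $\binom{2k}{k}$. It is symplectic for odd $k$, and a sum of hyperbolic planes for even $k$. This gives the necessity, and also the sufficiency for odd $k$.

For even $k$, the unimodular intersection form is rationally equivalent to $b_k^+\langle1\rangle\oplus b_k^-\langle-1\rangle$. Indeed, it becomes diagonal over $\mathbb Z$ after adding $\langle1\rangle\oplus\langle-1\rangle$, and Witt cancellation applies. Under the stated bounds it therefore embeds in $\bigwedge^k\Q^{2k}$. Corollary \ref{torus} completes the proof.
\end{proof}

\appendix

\section{Proof of Proposition \ref{initial}}\label{app}

\begin{proof}
Embed $N$ in a Euclidean space, and let $0<\epsilon<1$. Replace $N$ by a sufficiently fine secant polyhedron of a smooth triangulation \cite[\S 9]{Mu}. Then there is $\rho>0$ with the following property. Near each of its points $y$, the polyhedron $N$ is the graph of an $\epsilon$-Lipschitz PL function over the ball of radius $\rho$ about $y$ in an $n$-plane $E_y\ni y$. The orthogonal projection to $E_y$ is thus a PL chart.

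Take $\eta$ much smaller than $\rho$. Take a triangulation $K$ of $M$, with at most $\delta$ $n$-simplices at each vertex, so fine that the image under $f$ of every simplex has diameter less than $\eta$. The constants $\theta$ and $C$ below depend only on $n$, and not on $\epsilon$ or $\eta$.

\smallskip\noindent
{\it The vertices.} We choose the points $g_0(v)\in N$ one at a time, within distance $\eta$ of $f(v)$. For each simplex $\tau$ which consists of earlier vertices and spans a simplex with $v$, we require $g_0(v)$ to be at distance at least $\theta\eta$ from the affine span of the images of the vertices of $\tau$.

There are at most $2^n\delta$ such spans, and each has dimension less than $n$. For small $\theta$, the projections of their $\theta\eta$-neighborhoods cannot cover the ball of radius $\eta/2$ in $E_{f(v)}$, for reasons of volume. So the choice is possible.

Let $\ell$ be the linear extension of $v\mapsto g_0(v)$ to $K$. A $j$-simplex $\ell(\tau)$ has diameter at most $3\eta$ and volume at least $(\theta\eta)^j/j!$. Hence, after scaling by $1/\eta$, these simplices lie in a compact family of non-degenerate shapes. We give $\tau$ the metric of $\ell(\tau)$.

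\smallskip\noindent
{\it The higher simplices.} We extend $g_0$ over the skeleta so that $g_0-\ell$ is $C\epsilon$-Lipschitz on every simplex. Suppose that this has been done on $\partial\tau$. Let $P$ be the orthogonal projection to the plane $E_y$ at the image $y$ of a vertex of $\tau$, and take $y$ as the origin.

Extend $P(g_0-\ell)$ from $\partial\tau$ to a map $\psi$ on $\tau$ by coning, with the value $0$ at the barycenter. The boundary values vanish at the vertices, and the shapes are bounded. Hence $\psi$ is $C\epsilon$-Lipschitz, for a larger $C$. Define $g_0|_\tau$ to be the lift of $P\ell+\psi$ to the graph $N$.

The component of $g_0$ normal to $E_y$ is $C\epsilon$-Lipschitz, since the graph is $\epsilon$-Lipschitz. So is the normal component of $\ell$, since it is affine with values of size at most $3\epsilon\eta$ at the vertices. This completes the induction.

If $\epsilon$ was chosen with $C\epsilon<1$, then $g_0$ is injective on every simplex, which is (i). Moreover $g_0$ is within $C\eta$ of $f$, so it is homotopic to $f$ when $\eta$ is small.

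\smallskip\noindent
{\it General position.} Suppose that the images of pairwise disjoint $(n-1)$-simplices $\tau_0,\dots,\tau_n$ have a common point. The images of all simplices meeting them lie in a single chart. For $j=1,\dots,n$ in turn, replace $g_0$ in this chart by $g_0+\chi_j w_j$. Here $w_j$ is a small generic vector, and $\chi_j$ is the simplicial function equal to $1$ at the vertices of $\tau_j$ and to $0$ at all other vertices.

This translates $g_0(\tau_j)$, and fixes the images of the other $\tau_i$. After the $j$-th step, $g_0(\tau_0)\cap\dots\cap g_0(\tau_j)$ has dimension at most $n-1-j$. So the total intersection is finally empty. Property (i) persists, because a PL embedding of a simplex is bi-Lipschitz and $w_j$ is small. Emptiness of an intersection of compact sets also persists under small perturbations. We may therefore treat all such families, one after another.

Now fix $y\in N$, and consider the $(n-1)$-simplices whose images contain $y$. A maximal pairwise disjoint family of them has at most $n$ members, hence at most $n^2$ vertices. Every $n$-simplex $\sigma$ with $y\in g_0(\partial\sigma)$ contains one of these vertices. This proves (ii).
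\end{proof}

\end{document}
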